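\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\A{\mathcal{A}}
\newcommand\F{\mathbb{F}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\End{\operatorname{End}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\tb{\mathit{tb}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Rulings, satellites and the vanishing of Legendrian contact homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a combinatorial criterion for the Chekanov--Eliashberg algebra of a Legendrian link in $\R^3$ to have non-zero homology. It can be checked on a front in polynomial time and does not depend on the coefficient field. We also show that the existence of a finite-dimensional representation, of unspecified dimension, is decided by a linear program. Both results come from a correspondence between representations of any dimension, finite or infinite, and rulings that cover a front that many times. For satellites of stabilized knots the answers depend only on the pattern. As an application we find a Legendrian braid whose satellites never destabilize and whose satellite knot types are never Legendrian simple.
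\end{abstract}

\maketitle

\section{Introduction}

In \cite{EV} Etnyre and V\'ertesi showed how to classify the Legendrian satellites of a uniformly thick, Legendrian simple knot once the Legendrian patterns are understood. To understand a pattern one must first know which of its representatives destabilize, and for general patterns, even braided ones, this was left open. The standard way to prove that a Legendrian knot does not destabilize is to show that its Chekanov--Eliashberg algebra has non-zero homology \cite{Ch}. This amounts to showing that a finitely presented non-commutative ring is not zero, which is an undecidable problem in general. In this paper we solve it for every Legendrian link in $\R^3$.

We first fix notation. For a Legendrian link $\Lambda$ in the standard contact $\R^3$, let $(\A(\Lambda),\partial)$ be its fully non-commutative Chekanov--Eliashberg algebra over $\Z$, as in \cite{EN}. It is freely generated by the Reeb chords and by an invertible element $t$ for each component. A \emph{representation} over a field $\F$ is a unital ring map $\rho\colon\A(\Lambda)\to\End(V)$ with $\rho\circ\partial=0$, where $V$ is a non-zero $\F$-vector space. We impose no grading, and $V$ may have infinite dimension. A representation forces the homology to be non-zero.

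Representations of dimension one are augmentations, and they exist exactly when a front of $\Lambda$ has a normal ruling \cite{Fu,FI,Sa,Le}. Ng and Rutherford \cite{NR} showed that representations of a given finite dimension are detected by normal rulings of certain satellites. This gives one test for each dimension, but no way to stop testing. Moreover, finite dimensions do not tell the whole story. Sivek \cite{Si2} found a Legendrian knot with non-zero homology and no finite-dimensional representation, and a knot with maximal Thurston--Bennequin invariant and zero homology; see also \cite{SV}. On the algebraic side, Manolescu and Rozenblyum \cite{MR} recently proved that quasi-isomorphism and stable tame isomorphism are undecidable for semifree differential graded algebras. So one is led to the following questions.
\begin{enumerate}
\item\label{q1} Can one tell from a front whether the homology of $\A(\Lambda)$ vanishes?
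\item\label{q2} Can one tell whether $\A(\Lambda)$ has a representation of some finite dimension?
\item\label{q3} Do the answers depend on the coefficients?
\item\label{q4} Which patterns have satellites with non-zero homology?
\end{enumerate}

Our answers use \emph{rulings of degree $\kappa$}, where $\kappa\ge1$ is a cardinal. These are families of ruling disks that cover every arc of a front $\kappa$ times; see Definition~\ref{def:ruling}. Rulings of degree one are the usual normal rulings.

\begin{theorem}\label{thm:main}
Let $\F$ be a field and $\kappa\geq1$ a cardinal. Then $\A(\Lambda)$ has a representation of dimension $\kappa$ over $\F$ if and only if one, or equivalently every, front of $\Lambda$ has a ruling of degree $\kappa$.
\end{theorem}

Rulings are the solutions in cardinals of an explicit linear system, the \emph{ruling equations} of Section~\ref{sec:equations}. For a front with $N$ singular points and at most $n$ strands over any point, the number $M$ of unknowns is $O(Nn^2)$, whatever $\kappa$ is. This lets us answer Questions~(\ref{q1})--(\ref{q3}).

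\begin{theorem}\label{thm:vanish}
For a Legendrian link $\Lambda$ the following are equivalent.
\begin{enumerate}
\item The homology of $\A(\Lambda)$ over $\Z$ is non-zero.
\item The homology is non-zero over some field.
\item The homology is non-zero over every field.
\item A front of $\Lambda$ has a ruling of degree $\aleph_0$.
\end{enumerate}
Whether they hold can be decided in time polynomial in the size of a front.
\end{theorem}

\begin{theorem}\label{thm:finite}
The algebra $\A(\Lambda)$ has a finite-dimensional representation if and only if the ruling equations with $\kappa=1$ have a non-negative real solution. This can be decided in polynomial time. When it holds, there is a representation of dimension at most $2^M$ over every field.
\end{theorem}

By \cite{NR}, a knot with a finite-dimensional representation over $\Z/2$ maximizes $\tb$ in its knot type. So Theorem~\ref{thm:finite} gives a polynomial-time test that certifies maximality whenever a representation of any finite dimension does.

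Turning to Question~(\ref{q4}), write $Q(L)$ for the Legendrian satellite with pattern $Q$ and companion $L$, formed with the contact framing as in \cite{EV}. Closed rulings of patterns are defined in Section~\ref{sec:sat}.

\begin{theorem}\label{thm:sat}
If $Q$ has a closed ruling of degree $\kappa$, then $\A(Q(L))$ has a representation of dimension $\kappa$ for every Legendrian knot $L$. If $L$ is a stabilization, the converse holds. In particular, for stabilized $L$ the homology of $\A(Q(L))$ is non-zero exactly when $Q$ has a closed ruling of degree $\aleph_0$.
\end{theorem}

For $\kappa=1$ this is due to Ng and Rutherford \cite{NR}. Infinite degree gives new behavior. It is shown in \cite{EV} that braided satellites of uniformly thick, transversely simple knot types are transversely simple. The Legendrian analogue fails for every companion.

\begin{theorem}\label{thm:braid}
There is a connected Legendrian $5$-braid pattern $Q$ such that, for every Legendrian knot $L$:
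\begin{enumerate}
\item $\A(Q(L))$ has non-zero homology but no finite-dimensional representation;
\item $Q(L)$ does not destabilize and does not maximize $\tb$;
\item the knot type of $Q(L)$ is not Legendrian simple.
\end{enumerate}
\end{theorem}

The proof of Theorem~\ref{thm:main} follows the known route from augmentations to rulings. One sweeps the front from left to right and puts the resulting filtered complexes in Barannikov's normal form \cite{Ba}. This method comes from \cite{CP,He}, and it appears for sheaves in \cite{STZ}. The new point is that the change across a crossing can be described, in any dimension, by finitely many cardinals subject to linear equations, and that these cardinals are the only obstruction to gluing.

We note two limits of these results. They concern the algebra in which $t$ is a free invertible generator. When that algebra has zero homology, so do its specializations, such as Chekanov's original algebra with $t=1$. We do not claim the converse, and we do not decide vanishing for the specializations. Also, zero homology does not imply that a knot destabilizes \cite{Si2}, so we do not obtain a classification of Legendrian patterns.

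Section~\ref{sec:prelim} recalls the algebra and relates its homology to representations. Section~\ref{sec:rulings} introduces rulings and their equations. Section~\ref{sec:complexes} contains the linear algebra and the proofs of Theorems~\ref{thm:main}, \ref{thm:vanish} and~\ref{thm:finite}. Satellites are treated in Section~\ref{sec:sat}.

\section{Preliminaries}\label{sec:prelim}

We assume familiarity with fronts. A \emph{slice} of a front is its intersection with a vertical line that misses the cusps and crossings. The strands in a slice are numbered from the top. A front is a \emph{plat} if all its left cusps are at the far left and all its right cusps are at the far right, joining strands $2l-1$ and $2l$ in both cases.

\subsection{The algebra of a plat}

We place a base point at every right cusp. There are maps of differential algebras in both directions between the resulting algebra and the one with a single base point on each component \cite{NR,NRSSZ}. The same is true for the algebras of Legendrian isotopic links. So these choices affect neither the vanishing of homology nor the dimensions of representations.

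Take a plat with $n$ strands and crossings $c_1,\dots,c_N$, listed from the left. Let $P_k$ be the $n\times n$ matrix of the transposition $(k\ k+1)$. Let $E_k(c)$ be the identity matrix with $c$ added in position $(k,k+1)$. Define strictly upper triangular matrices $B_0,\dots,B_N$ as follows. The matrix $B_0$ has entries $\pm1$ in the positions $(2l-1,2l)$ and zeros elsewhere. If $c_r$ involves strands $k$ and $k+1$, then $B_r$ is obtained from
\[
P_k\,E_k(c_r)^{-1}\,B_{r-1}\,E_k(c_r)\,P_k
\]
by replacing its $(k+1,k)$ entry, which is $(B_{r-1})_{k,k+1}$, by zero.

The algebra $\A$ of the plat is freely generated by the $c_r$ and, for the $l$th right cusp, by a chord $x_l$ and an invertible element $t_l$. It is $\Z/2$-graded, with $t_l$ even, and $\partial$ satisfies the signed Leibniz rule. After changing the signs of some generators and inverting some $t_l$, the differential is
\begin{equation}\label{eq:dga}
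\partial c_r=\pm(B_{r-1})_{k,k+1},\qquad \partial x_l=t_l+(B_N)_{2l-1,2l},\qquad \partial t_l=0 .
\end{equation}
This is the differential of \cite{Ng}, in the bordered form of \cite{Si1} with the signs of \cite{NRSSZ}. The entries of $B_r$ count left halves of disks. The values of the signs $\pm$ will play no role.

\subsection{Homology and representations}

The next lemma is a version of a theorem of Dimitroglou Rizell \cite{DR}. We include a proof because of the invertible generators.

\begin{lemma}\label{lem:rep}
The homology $H$ of $\A\otimes\F$ is non-zero if and only if $\A$ has a representation over $\F$.
\end{lemma}

\begin{proof}
Work over $\F$. If $H=0$ then $1$ is a boundary, so there is no representation.

Suppose $H\ne0$, and choose a linear map $\iota\colon H\to\A$ sending each class to a cycle representing it. We construct an algebra map $\rho\colon\A\to\End(H)$ and a linear map $h\colon \A\to\Hom(H,\A)$ with
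\[
h(xy)=h(x)\rho(y)+(-1)^{|x|}x\,h(y),
\]
such that
\begin{equation}\label{eq:transfer}
\rho(\partial x)=0\qquad\text{and}\qquad x\,\iota-\iota\,\rho(x)=\partial h(x)+h(\partial x).
\end{equation}
Both maps are determined by their values on generators. Expanding shows that \eqref{eq:transfer} holds for $xy$ if it holds for $x$ and $y$.

For $t=t_l$, let $\rho(t)$ be the automorphism of $H$ given by left multiplication, and choose $h(t)$ satisfying \eqref{eq:transfer}. Then \eqref{eq:transfer} also holds for $t^{-1}$, with $h(t^{-1})=-t^{-1}h(t)\rho(t)^{-1}$.

Now treat $c_1,\dots,c_N$ and then the $x_l$ in order. If $a$ is the next generator, then $y=\partial a$ lies in the subalgebra already treated. Applying \eqref{eq:transfer} to the cycle $y$ gives
\[
\iota\,\rho(y)=y\,\iota-\partial h(y)=\partial\bigl(a\,\iota-h(y)\bigr).
\]
No non-zero value of $\iota$ is a boundary. Hence $\rho(y)=0$, and $a\,\iota-h(y)$ takes values in cycles. We can therefore write it as $\iota\,\rho(a)+\partial h(a)$, which defines $\rho(a)$ and $h(a)$.
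\end{proof}

\section{Rulings of arbitrary degree}\label{sec:rulings}

\subsection{Eyes and rulings}

An \emph{eye} in a front is a pair of paths, each moving from left to right, that begin together at a left cusp, end together at a right cusp, and do not meet in between. At a crossing of strands $k$ and $k+1$, a path either goes straight or turns. It \emph{turns above} if it stays in position $k$, and \emph{turns below} if it stays in position $k+1$. We order the remaining positions by
\[
k+2\prec k+3\prec\dots\prec n\prec 1\prec\dots\prec k-1 .
\]

\begin{definition}\label{def:ruling}
A \emph{ruling of degree $\kappa$} is a family of eyes, with repetitions allowed, satisfying two conditions.
\begin{enumerate}
\item Every arc of the front between singular points lies on exactly $\kappa$ of the paths.
\item At each crossing, the eyes that turn below can be matched bijectively with the eyes that turn above. The matching must satisfy $i\prec j$ whenever an eye turning below, with its other path in position $i$, is matched with an eye turning above, with its other path in position $j$.
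\end{enumerate}
For the front of a tangle we use the same definition, but also let eyes begin and end at the two ends of the tangle.
\end{definition}

The condition $i\prec j$ says that matched eyes are disjoint or nested near the crossing. So the definition is invariant under horizontal and vertical reflections.

\subsection{The ruling equations}\label{sec:equations}

For a slice, let $m_{ij}=m_{ji}$ be the number of eyes with paths on strands $i$ and $j$. We call these cardinals the \emph{weights} of the slice. They satisfy the following \emph{ruling equations}.

\smallskip
\noindent\emph{At a cusp} joining strands $k$ and $k+1$, we have $m_{k,k+1}=\kappa$, and all other weights involving $k$ or $k+1$ are zero. The remaining weights agree with the corresponding weights on the other side of the cusp.

\smallskip
\noindent\emph{At a crossing} of strands $k$ and $k+1$, let $m$ and $m'$ be the weights on the left and on the right. Then $m_{k,k+1}=m'_{k,k+1}=0$, and $m'_{ij}=m_{ij}$ for $i,j\notin\{k,k+1\}$. Furthermore there are cardinals $\alpha_i$, $\beta_i$, and $s_{ij}$ for $i\prec j$, such that for all $i\notin\{k,k+1\}$
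\begin{equation}\label{eq:crossing}
\begin{aligned}
m_{k,i}&=\alpha_i+\sum_{j\prec i}s_{ji}, &\qquad m'_{k,i}&=\beta_i+\sum_{j\prec i}s_{ji},\\
m_{k+1,i}&=\beta_i+\sum_{j\succ i}s_{ij}, & m'_{k+1,i}&=\alpha_i+\sum_{j\succ i}s_{ij}.
\end{aligned}
\end{equation}
Here $\alpha_i$ and $\beta_i$ count eyes that go straight, and $s_{ij}$ counts matched pairs.

\smallskip
Conversely, every solution in cardinals comes from a ruling. The equations preserve the total weight $\sum_j m_{ij}$ along each strand, so that total is always $\kappa$. (For a tangle we assume this at the left end.) We can then build the eyes from left to right, partitioning the partly built eyes at each crossing as \eqref{eq:crossing} prescribes.

\begin{lemma}\label{lem:plat}
Every front can be changed into a plat by a Legendrian isotopy that does not affect the existence of a ruling of degree $\kappa$.
\end{lemma}

\begin{proof}
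Push each cusp up across the strands above it by Reidemeister~II moves, and then stretch it to the far left or far right. The stretching clearly does not affect rulings. By symmetry, it remains to consider one move on a right cusp joining strands $k$ and $k+1$. The move replaces it by a crossing of $k+1$ and $k+2$, then a crossing of $k$ and $k+1$, then a right cusp joining $k+1$ and $k+2$. It suffices to show that no eye turns at the new crossings.

An eye turning below at the second crossing would end at the cusp. Both of its paths would then pass through the first crossing, which is impossible. So nothing turns at the second crossing. An eye turning below at the first crossing also ends at the cusp, so its other path is in position $k$. This position is last in the order $\prec$ for that crossing, so the eye cannot be matched. Hence nothing turns at the first crossing either.
\end{proof}

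\section{Filtered complexes}\label{sec:complexes}

All vector spaces in this section are over $\F$ and have arbitrary dimension.

\subsection{Normal forms}

\begin{lemma}\label{lem:flags}
Let $0=I_0\subset\dots\subset I_r=W$ and $0=K_0\subset\dots\subset K_s=W$ be flags of subspaces. Choose a complement $W_{ij}$ to $I_{i-1}\cap K_j+I_i\cap K_{j-1}$ in $I_i\cap K_j$. Then $W=\bigoplus W_{ij}$, and
\[
I_i=\bigoplus_{i'\le i,\ j}W_{i'j},\qquad K_j=\bigoplus_{i,\ j'\le j}W_{ij'} .
\]
\end{lemma}

\begin{proof}
By induction on $i+j$, the spaces $W_{i'j'}$ with $i'\le i$ and $j'\le j$ span $I_i\cap K_j$. In a non-trivial relation among these spaces, take the non-zero term $w\in W_{ij}$ with $(i,j)$ lexicographically largest. Then $w\in I_{i-1}+I_i\cap K_{j-1}$. Since $w\in K_j$, we get $w\in I_{i-1}\cap K_j+I_i\cap K_{j-1}$, so $w=0$, a contradiction.
\end{proof}

Let $C=V_1\oplus\dots\oplus V_n$ and $F_i=V_1\oplus\dots\oplus V_i$. A \emph{triangular complex} is a linear map $d\colon C\to C$ with $d(F_i)\subset F_{i-1}$ and $\ker d=\operatorname{im}d$. Isomorphisms are required to carry each $F_i$ onto the corresponding subspace. So they are upper triangular block matrices with invertible diagonal blocks. The \emph{weights} of $d$ are the cardinals
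\begin{equation}\label{eq:weights}
m_{ij}=m_{ji}=\dim\frac{F_i\cap dF_j}{F_{i-1}\cap dF_j+F_i\cap dF_{j-1}},\qquad i<j .
\end{equation}
The following is Barannikov's normal form \cite{Ba}.

\begin{lemma}\label{lem:bar}
There are subspaces $U_{ij}$, for $i\ne j$, of dimension $m_{ij}$, with $F_l=\bigoplus_{i\le l}\bigoplus_jU_{ij}$ for every $l$. For $i<j$, the map $d$ kills $U_{ij}$ and takes $U_{ji}$ isomorphically onto $U_{ij}$. Consequently:
\begin{enumerate}
\item the weights determine $d$ up to isomorphism, and $\sum_jm_{ij}=\dim V_i$;
\item the block $d_{k,k+1}\colon V_{k+1}\to V_k$ is zero if and only if $m_{k,k+1}=0$;
\item this block is invertible if and only if all weights involving $k$ or $k+1$, other than $m_{k,k+1}$, vanish.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:flags} to the flags $F_i\cap\ker d$ and $dF_j$ in $\ker d$. Since $dF_j\subset F_{j-1}$, only the summands with $i<j$ can be non-zero. Call them $U_{ij}$, and choose $U_{ji}\subset F_j$ mapping isomorphically onto $U_{ij}$. All these spaces are independent. If $x\in F_l$ then $dx\in dF_l$. So, after subtracting elements of the spaces $U_{ji}$ with $i<j\le l$, we may assume $x\in F_l\cap\ker d$. This gives the formula for $F_l$, and the consequences follow.
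\end{proof}

\subsection{Crossings}

If $d_{k,k+1}=0$, then exchanging the summands $V_k$ and $V_{k+1}$ gives a second triangular complex $P_kdP_k$.

\begin{proposition}\label{prop:crossing}
Two systems of cardinals $m$ and $m'$ are the weights of $d$ and $P_kdP_k$, for some triangular complex $d$ with $d_{k,k+1}=0$, if and only if they satisfy the ruling equations at a crossing of strands $k$ and $k+1$.
\end{proposition}

\begin{proof}
Suppose $d$ is given. Then $m_{k,k+1}=m'_{k,k+1}=0$. The two complexes have the same subspaces $F_l$ for $l\ne k$, so \eqref{eq:weights} gives $m'_{ij}=m_{ij}$ for $i,j\notin\{k,k+1\}$.

Put $A=V_k$, $B=V_{k+1}$ and $W=F_{k+1}/F_{k-1}=A\oplus B$, with projections $\pi_A$ and $\pi_B$. For $i\notin\{k,k+1\}$ let $G_i\subset W$ be the image of
\[
F_{k+1}\cap dF_i\quad\text{if } i>k+1,\qquad\qquad F_{k+1}\cap d^{-1}(F_i)\quad\text{if } i<k .
\]
These subspaces are the same for both complexes. In the normal form of $d$, the space $G_i$ is the image of $\bigoplus_{l\preceq i}(U_{k,l}\oplus U_{k+1,l})$. Hence the $G_i$ form a flag that increases in the order $\prec$ and ends with $W$. Moreover, $m_{k,i}$ and $m_{k+1,i}$ are the dimensions of the $i$th graded pieces of the flags induced on the subspace $A$ and on the quotient $W/A\cong B$. For $m'$ the same holds with $A$ and $B$ exchanged. Thus
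\[
m_{k,i},\quad m_{k+1,i},\quad m'_{k,i},\quad m'_{k+1,i}
\]
are the dimensions of the $i$th graded pieces of the flags
\[
A\cap G_\bullet,\quad \pi_BG_\bullet,\quad B\cap G_\bullet,\quad \pi_AG_\bullet ,
\]
respectively.

Apply Lemma~\ref{lem:flags} to the flags $\pi_AG_i$ and $A\cap G_j$ in $A$. Since $A\cap G_j\subset\pi_AG_j$, we get $A=\bigoplus_{i\preceq j}A_{ij}$. In the same way $B=\bigoplus_{i\preceq j}B_{ij}$. We claim that
\[
\dim A_{ij}=\dim B_{ij}\qquad\text{for } i\prec j .
\]
Given the claim, \eqref{eq:crossing} holds with $\alpha_i=\dim A_{ii}$, $\beta_i=\dim B_{ii}$ and $s_{ij}=\dim A_{ij}$.

To prove the claim, for $i\preceq j$ set
\[
Y_{ij}=\{w\in G_i:\pi_Aw\in G_j\}=\{w\in G_i:\pi_Bw\in G_j\}.
\]
The two descriptions agree because $\pi_Aw+\pi_Bw=w\in G_j$. The map $\pi_A$ takes $Y_{ij}$ onto $\pi_AG_i\cap(A\cap G_j)$, and its kernel $B\cap G_i$ lies in $Y_{ii}$. Let $i^-$ and $j^-$ denote predecessors, with $G_{i^-}=0$ if $i$ comes first. When $i\prec j$ we have $Y_{ii}\subset Y_{ij^-}$. So $\pi_A$ induces an isomorphism
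\[
Y_{ij}/(Y_{i^-j}+Y_{ij^-})\cong A_{ij}.
\]
Likewise $\pi_B$ identifies this quotient with $B_{ij}$. This proves the claim.

For the converse we take a direct sum of small complexes. To \emph{join} a vector $w\in V_k\oplus V_{k+1}$ to position $i$ means to add a generator $e\in V_i$, with $de=w$ and $dw=0$ if $i>k+1$, or with $dw=e$ and $de=0$ if $i<k$. The summands are:
\begin{itemize}
\item $m_{ij}$ cancelling pairs in positions $i$ and $j$, for $i,j\notin\{k,k+1\}$;
\item $\alpha_i$ copies of a generator of $V_k$ joined to $i$;
\item $\beta_i$ copies of a generator of $V_{k+1}$ joined to $i$;
\item $s_{ij}$ copies of the complex with generators $u\in V_k$ and $v\in V_{k+1}$, in which $u+v$ is joined to $i$ and $u$ is joined to $j$.
\end{itemize}
In the last summand the flag $G$ is $0\subset\langle u+v\rangle\subset\langle u,v\rangle$, with jumps at $i$ and $j$. The induced flags on $\langle u\rangle$ and on $\langle v\rangle$ jump at $j$, and those on the two quotients jump at $i$. So the direct sum has weights $m$ before the exchange and $m'$ after it.
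\end{proof}

A representation provides only one free operator at each crossing. The next lemma shows that this is enough.

\begin{lemma}\label{lem:slide}
Let $d$ be a triangular complex on $V^n$ with weights $m$. Suppose $m$ and $m'$ satisfy the ruling equations at a crossing of strands $k$ and $k+1$. Then $d_{k,k+1}=0$, and there is $c\in\End(V)$ such that $P_kE_k(c)^{-1}dE_k(c)P_k$ has weights $m'$.
\end{lemma}

\begin{proof}
The block vanishes by Lemma~\ref{lem:bar}. Let $\tilde d$ be a complex given by Proposition~\ref{prop:crossing}. By Lemma~\ref{lem:bar} we may regard it as a complex on $V^n$, and $d=g\tilde dg^{-1}$ for an upper triangular isomorphism $g$. Put $c=g_{k,k+1}g_{k+1,k+1}^{-1}$. Then $g'=E_k(c)^{-1}g$ has zero $(k,k+1)$ block, so $P_kg'P_k$ is upper triangular. It conjugates $P_k\tilde dP_k$ to $P_kE_k(c)^{-1}dE_k(c)P_k$.
\end{proof}

\subsection{Proofs of the main theorems}

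\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:plat} we may assume the front is a plat. Let $\dim V=\kappa$. The matrix $B_0$ defines a triangular complex $d_0$ on $V^n$, and its weights are those prescribed by the left cusps.

Let $\rho$ be a representation on $V$, and put $d_r=\rho(B_r)$. If $c_r$ involves strands $k$ and $k+1$, then \eqref{eq:dga} gives $(d_{r-1})_{k,k+1}=0$. Therefore
\begin{equation}\label{eq:step}
d_r=P_k\,E_k(\rho(c_r))^{-1}\,d_{r-1}\,E_k(\rho(c_r))\,P_k .
\end{equation}
By induction each $d_r$ is a triangular complex. Conjugation by $E_k(\rho(c_r))$ does not change weights. So by Proposition~\ref{prop:crossing} the weights of the $d_r$ satisfy the ruling equations at every crossing. The blocks $(d_N)_{2l-1,2l}=-\rho(t_l)$ are invertible, so by Lemma~\ref{lem:bar} the equations at the right cusps hold as well.

Conversely, take a solution of the ruling equations. Using Lemma~\ref{lem:slide}, choose $\rho(c_1),\dots,\rho(c_N)$ in turn so that the complexes defined by \eqref{eq:step} have the given weights. Then $\rho(B_r)=d_r$ and $\rho(\partial c_r)=0$ for all $r$. By Lemma~\ref{lem:bar} the blocks $(d_N)_{2l-1,2l}$ are invertible. Setting $\rho(t_l)=-(d_N)_{2l-1,2l}$ and $\rho(x_l)=0$ completes the representation.
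\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanish}]
Regard $\kappa$ as one more unknown. Each ruling equation then says that two sums of unknowns, possibly empty, are equal. Call a set of unknowns \emph{balanced} if, for every equation, it meets the left side exactly when it meets the right side. The set of non-zero unknowns in a solution is balanced. Conversely, giving the value $\aleph_0$ to the members of a balanced set, and $0$ to all other unknowns, produces a solution. So the following are equivalent: there is a ruling of some degree; there is a ruling of degree $\aleph_0$; some balanced set contains $\kappa$.

Together with Lemma~\ref{lem:rep} and Theorem~\ref{thm:main}, this shows that (2), (3) and (4) are equivalent. A complex of free abelian groups is acyclic if and only if it is acyclic over every field, so (1) and (2) are equivalent.

For the algorithm, start with the set of all unknowns. Whenever one side of an equation has no remaining unknown, delete the unknowns on its other side. No member of a balanced set is ever deleted, and the process ends with a balanced set after at most $M+1$ deletions. The homology is non-zero exactly when $\kappa$ survives.
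\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
A ruling of finite degree is a solution in non-negative integers, and dividing by the degree gives a real solution with $\kappa=1$. The existence of such a real solution is a linear programming problem, so it can be decided in polynomial time \cite{Sch}.

If there is a real solution, there is a basic one. Its entries are rational, and a common denominator is a non-zero minor of the coefficient matrix. Each of the $M$ columns of that matrix has at most four non-zero entries, all $\pm1$. By Hadamard's inequality the minor is at most $2^M$ in absolute value. Clearing denominators gives a ruling of degree at most $2^M$, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Satellites}\label{sec:sat}

We present a Legendrian pattern $Q$ by the front of a tangle with $n$ endpoints on each side. A \emph{closed ruling} of $Q$ is a ruling of this tangle with the same weights at its two ends.

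To draw $Q(L)$, take $n$ copies of a front of $L$, shifted slightly in the vertical direction, and insert the tangle along a short arc. Each arc of $L$ becomes a \emph{group} of $n$ adjacent strands. We assume that the tangle and the copies of the various singular points of $L$ lie over disjoint intervals. At a right cusp of $L$, call the upper group $u_1,\dots,u_n$ and the lower group $v_1,\dots,v_n$, numbered from the top. Then $u_j$ crosses $v_i$ exactly when $i<j$, and $u_i$ meets $v_i$ in a cusp. Left cusps are the mirror image.

\subsection{Thin rulings}

Following \cite{NR}, call a set of adjacent strands in a slice \emph{thin} if no eye has exactly one path on it. The lemmas below also hold after horizontal or vertical reflection.

\begin{lemma}\label{lem:commute}
Suppose two consecutive singular points of a ruled tangle involve disjoint sets of strands. If their order is exchanged, the new tangle has a ruling with the same weights in all slices except possibly the one between the two points.
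\end{lemma}

\begin{proof}
This is clear if one of the points is a cusp. For crossings in positions $k$ and $l$ with $|k-l|\geq2$, start with a triangular complex having the given weights on the left. By Lemma~\ref{lem:slide}, conjugating by suitable matrices $E_k(c)P_k$ and then $E_l(c')P_l$ produces the given weights on the right. These matrices commute. The first conjugation does not change the $(l,l+1)$ block, and the second does not change the $(k,k+1)$ block. So we may conjugate in the other order and apply Proposition~\ref{prop:crossing}.
\end{proof}

\begin{lemma}\label{lem:pass}
Suppose a strand $b$ descends through a set $I$ of adjacent strands by consecutive crossings. Then in no slice of this tangle does an eye have one path on $b$ and the other on $I$. The weights between strands of $I$ are the same at both ends. If $I$ is thin at one end, it is thin at the other.
\end{lemma}

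\begin{proof}
Suppose some eye has one path on $b$ and the other on a strand $a\in I$ that $b$ has yet to cross. Consider the last slice where such an eye exists. At the next crossing the eye must turn above. It is matched with an eye whose other path comes before $a$ in the order $\prec$, and so lies on another strand of $I$ that $b$ has yet to cross. After the crossing the matched eye has a path on $b$, contrary to the choice of slice. Rotating the picture by $\pi$ handles the strands that $b$ has already crossed.

An eye that turns at one of the crossings has a path on $b$ just before or just after it. So its other path is not on $I$. Hence eyes with both paths on $I$ never turn, and no other eye comes to have both paths on $I$. If $I$ is thin at one end, then nothing turns at all.
\end{proof}

\begin{lemma}\label{lem:cusp}
In the slice just to the left of the $n$-copy of a right cusp, the union of the two groups is thin. Moreover, the weight between $u_i$ and $u_j$ equals the weight between $v_i$ and $v_j$.
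\end{lemma}

\begin{proof}
Every path on these $2n$ strands ends at one of the $n$ cusps, together with the other path of its eye. This proves the first claim.

For the second claim we use induction on $n\geq2$. The first crossing is between $u_n$ and $v_1$. By Lemma~\ref{lem:commute} we may arrange the remaining singular points in either of two orders.
\begin{itemize}
\item[(a)] First $v_1$ rises through $u_n,\dots,u_2$ and meets $u_1$, leaving an $(n-1)$-copy.
\item[(b)] First $u_n$ descends through $v_1,\dots,v_{n-1}$ and meets $v_n$, leaving an $(n-1)$-copy.
\end{itemize}
By Lemma~\ref{lem:pass} and induction, order (a) proves the claim for $2\le i<j$, and order (b) proves it for $i<j\le n-1$. Only the pair $(1,n)$ remains.

Order (a) shows that just after the first crossing no eye lies on $u_1$ and $u_n$, since such an eye could not end at the cusp of $u_1$. So every eye that starts on $u_1$ and $u_n$ turns at the first crossing. It is matched with an eye whose other path comes before $u_1$ in the order $\prec$, and so lies on some $v_l$ with $l\ge2$. After the crossing the matched eye lies on $u_n$ and $v_l$. Lemma~\ref{lem:pass}, applied in order (b), gives $l=n$. Thus every eye on $u_1$ and $u_n$ is matched with an eye on $v_1$ and $v_n$. By symmetry the reverse holds too, so the two weights are equal.
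\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sat}]
Suppose $Q$ has a closed ruling with weights $m$ at its ends. Give every group the weights $m$, with no eye running between different groups. Where two groups cross, let all eyes go straight. At a right cusp of $L$, for each $i<j$, match the eyes on $u_i$ and $u_j$ with the eyes on $v_i$ and $v_j$, and let them turn at the crossing of $u_j$ with $v_i$. Matched eyes are disjoint, and they end at the $i$th and $j$th cusps, respectively. Treat left cusps in the same way. This gives a ruling of $Q(L)$ of the same degree, and Theorem~\ref{thm:main} gives the representation.

Now let $L$ be a stabilization, drawn with a small zigzag, and suppose $Q(L)$ has a ruling of degree $\kappa$. In a slice through the zigzag we see an upper, a middle and a lower group. By Lemma~\ref{lem:cusp}, the union of the upper and middle groups is thin, and so is the union of the middle and lower groups. Hence the middle group is thin.

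Follow $L$ from the zigzag in both directions until we reach the two ends of the tangle. Singular points away from the group we are following do not affect its eyes. At crossings of $L$ we use Lemmas~\ref{lem:commute} and~\ref{lem:pass}, and at cusps of $L$ we use Lemma~\ref{lem:cusp}. In each case the group remains thin and its weights do not change. So the ruling restricts to a closed ruling of $Q$. The last statement of the theorem follows from Theorem~\ref{thm:vanish}.
\end{proof}

\subsection{Legendrian braid satellites}

We use three of the basic Legendrian braids of \cite{EV}. Let $X_k$ be a crossing of strands $k$ and $k+1$. Let $D_k$ be the tangle in which strand $k$ \emph{jumps} down across strand $k+1$ by a zigzag. It consists of a left cusp just below strand $k+1$, then a crossing in positions $k+1$ and $k+2$, then a right cusp in positions $k$ and $k+1$. Let $U_k$ be its vertical reflection, in which strand $k+1$ jumps up across strand $k$. As smooth braids, $X_k=\sigma_k$ and $D_k=U_k=\sigma_k^{-1}$.

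\begin{lemma}\label{lem:jump}
At either end of $D_k$ or $U_k$, every eye on the jumping strand has its other path on the strand being jumped. Conversely, weights at the left end with this property, and with total $\kappa$ on each strand, extend to a ruling. The weights at its right end are obtained by exchanging positions $k$ and $k+1$.
\end{lemma}

\begin{proof}
Consider $D_k$. An eye on strand $k$ ends at the right cusp, so its other path passes through the crossing. That path cannot come from the left cusp, since the eyes born there have their second path on the outgoing strand. So it comes from strand $k+1$. The right end is symmetric. For the converse, match the $\kappa$ eyes on strands $k$ and $k+1$ with the $\kappa$ eyes born at the left cusp. Let these turn at the crossing, and let all other eyes go straight.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:braid}]
Reading from left to right, let
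\[
Q=D_2\,D_1\,X_3\,U_1\,U_2\,X_1\,X_3\,D_4 .
\]
Its permutation is $1\to2\to3\to5\to4\to1$, so the pattern is connected. We construct a closed ruling of degree $\aleph_0$. The pair $45$ has weight $\aleph_0$ between any two blocks. The only other non-zero weights also equal $\aleph_0$, and they lie on the pairs shown here:
\[
\{13,23\}\xrightarrow{D_2}\{12,23\}\xrightarrow{D_1}\{12,13\}\xrightarrow{X_3}\{12,13\}\xrightarrow{U_1}\{12,23\}\xrightarrow{U_2}\{13,23\}.
\]
The remaining blocks $X_1$, $X_3$ and $D_4$ preserve the last set of weights. At the jumps we use Lemma~\ref{lem:jump}. At $X_1$ all eyes go straight. At each $X_3$ all eyes through the crossing turn, which is allowed because $5\prec1\prec2$ there. By Theorem~\ref{thm:sat}, the homology of $\A(Q(L))$ is non-zero for every $L$. In particular $Q(L)$ does not destabilize.

Next take any ruling of $Q(L)$, of degree $\kappa$, and consider the slice between $D_2$ and $D_1$. By Lemma~\ref{lem:jump}, all eyes on the first and third strands of the pattern have their other path on the second. Hence $2\kappa\le\kappa$, so $\kappa$ is infinite. By Theorem~\ref{thm:main} there is no finite-dimensional representation.

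Finally, form a pattern $Q'$ from $Q$ by two changes. Replace $D_2D_1$ by a single zigzag taking strand $3$ up across strands $2$ and $1$. Replace $U_1U_2$ by a single zigzag taking strand $1$ down across strands $2$ and $3$. The smooth braid and the writhe are unchanged, and there is one fewer zigzag in each direction. So $Q'(L)$ has the same knot type and rotation number as $Q(L)$, and
\[
\tb(Q'(L))=\tb(Q(L))+2 .
\]
Thus $Q(L)$ does not maximize $\tb$. Stabilizing $Q'(L)$ once with each sign gives a knot with the same classical invariants as $Q(L)$. The two are not Legendrian isotopic, because $Q(L)$ does not destabilize.
\end{proof}

\end{document}
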